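\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hgt}{\operatorname{ht}}

\title{A Single Equation for the Algebraicity of\\ Rigid Fuchsian Systems and Its Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an irreducible rigid local system on the punctured sphere, with local monodromies of finite order, has finite monodromy if and only if one explicit equation holds. The equation involves only the orders of certain products of local eigenvalues. It applies to every rigid spectral type, in every rank and with any number of singular points.

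The criterion comes from a closed formula for the degree of the Griffiths line bundle of a rigid local system. In rank two, this is the formula for the area of a hyperbolic triangle. The degree vanishes exactly when the invariant hermitian form is definite. Thus the formula extends the interlacing criterion of Beukers and Heckman to all rigid systems.

In the additive limit, each rigid spectral type gives an inequality of Hlawka type. Its equality case describes the generic points of the corresponding face of the Klyachko cone. We also obtain a short proof and a quantitative form of Belkale's answer to a question of Katz.
\end{abstract}

\section{Introduction}

Let $V$ be an irreducible complex local system of rank $n\ge2$ on $\CP^1\setminus\{z_1,\dots,z_k\}$. It is given by matrices $T_1,\dots,T_k$ with product $1$. It is \emph{rigid} if the conjugacy classes of the $T_p$ determine it up to isomorphism. We want to know when its monodromy group is unitary, and when it is finite. Finiteness means that all solutions of a Fuchsian system with this monodromy are algebraic.

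In both questions one may assume that the $T_p$ are diagonalizable with eigenvalues of modulus one, and we do so throughout. Write the distinct eigenvalues of $T_p$ as $\exp(-2\pi i\lambda_{p,l})$, $1\le l\le r_p$, and let $m_{p,l}$ be their multiplicities. The real numbers $\lambda_{p,l}$ are the \emph{exponents} of $V$. The array $\alpha=(m_{p,l})$ is its \emph{spectral type}.

Let $\Lambda$ be the lattice of integer arrays $\beta=(\beta_{p,l})$ for which $\rk\beta=\sum_l\beta_{p,l}$ does not depend on $p$. Put
\[
(\beta,\gamma)=\sum_{p,l}\beta_{p,l}\gamma_{p,l}-(k-2)\rk\beta\,\rk\gamma,
\qquad
\lambda(\beta)=\sum_{p,l}\lambda_{p,l}\beta_{p,l}.
\]
Taking determinants gives $\lambda(\alpha)\in\Z$.

The lattice $\Lambda$ is the root lattice of a star-shaped graph. The central simple root $e_0$ has $1$ in each position $(p,1)$. The simple root $e_{p,l}$, for $l<r_p$, has $-1$ in position $(p,l)$ and $1$ in position $(p,l+1)$. All their other entries are zero. The reflection in $e_{p,l}$ exchanges two labels, and the reflection in $e_0$ is the effect of middle convolution on spectral types. The system $V$ is rigid if and only if $\alpha$ is a real root \cite{K,CB2}.

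\begin{definition}
A \emph{splitting} of a real root $\alpha$ is an unordered decomposition $\alpha=\beta+\gamma$ into two roots of positive rank, at least one of which, say $\beta$, is real. Its \emph{weight} is the positive integer $w_\beta=(\alpha,\beta)$.
\end{definition}

If both summands are real, the weight is $1$. For an even function $f$ of period $1$, set
\begin{equation}\label{eq:S}
S[f]=\sum_{\text{splittings}}w_\beta\,f\bigl(\lambda(\beta)\bigr)
-\sum_p\sum_{l<l'}\min(m_{p,l},m_{p,l'})\,f(\lambda_{p,l}-\lambda_{p,l'}).
\end{equation}
When $\lambda(\alpha)=0$, we use the same notation for any even $f$. The sum has $O(n^2)$ terms, and its shape depends only on the spectral type. We will see that
\begin{equation}\label{eq:one}
S[1]=n-1.
\end{equation}

For a rational number $x$ with reduced denominator $q$, put
\[
\rho(x)=\frac1{q^2}\prod_{\ell\mid q,\ \ell\text{ prime}}(-\ell).
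\]
For $q=2,3,4,5,6$ the values are $-\frac12,-\frac13,-\frac18,-\frac15,\frac16$. The main result is the following.

\begin{theorem}\label{thm:finite}
Let $V$ be an irreducible rigid local system of rank $n$ whose local monodromies have finite order. Then $S[\rho]\le n-1$. The monodromy group of $V$ is finite if and only if
\[
S[\rho]=n-1.
\]
\end{theorem}

In particular, for a given rigid type, finiteness depends only on the denominators of the numbers $\lambda(\beta)$ and $\lambda_{p,l}-\lambda_{p,l'}$.

The proof measures how far $V$ is from being unitary. A rigid $V$ carries a complex variation of Hodge structure \cite{S1}. Let $d_j$ be the parabolic degree of its $j$-th Hodge bundle, and let
\[
\delta(V)=\sum_j j\,d_j
\]
be the parabolic degree of its Griffiths line bundle. This number is nonnegative, and it vanishes exactly when $V$ is unitary. Put $B(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part of $x$.

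\begin{theorem}\label{thm:degree}
For every irreducible rigid $V$ as above,
\[
2\,\delta(V)=S[B].
\]
Hence $S[B]\ge0$, and the invariant hermitian form of $V$ is definite if and only if $S[B]=0$.
\end{theorem}

The third result concerns the additive Deligne--Simpson problem.

\begin{theorem}\label{thm:additive}
Let $\alpha=(m_{p,l})$ be a real root of rank $n\ge2$ with positive entries. For all real $\lambda$ with $\lambda(\alpha)=0$,
\begin{equation}\label{eq:hlawka}
\sum_{\text{\rm splittings}}w_\beta\,|\lambda(\beta)|\ \ge\
\sum_p\sum_{l<l'}\min(m_{p,l},m_{p,l'})\,|\lambda_{p,l}-\lambda_{p,l'}|.
\end{equation}
Suppose that $A_1+\dots+A_k=0$ is an irreducible tuple of diagonalizable matrices of type $\alpha$ with eigenvalues $\lambda_{p,l}$. Then it is conjugate to a hermitian tuple if and only if equality holds in \eqref{eq:hlawka}.
\end{theorem}

For rational exponents, call their least common denominator $N$ the \emph{level} of $V$.

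\begin{corollary}\label{cor:level}
Let $V$ be irreducible and rigid, of rank $n\ge2$ and level $N$.
\begin{enumerate}
\item If $N$ is prime, the mean of $\delta$ over the Galois conjugates of $V$ equals $\frac{n-1}{12}\bigl(1+\frac1N\bigr)$, whatever the type and the exponents are. In particular, the monodromy is infinite.
\item If the monodromy is finite and every $T_p$ has at most $r$ distinct eigenvalues, then $N$ has a prime factor at most $r+1$.
\end{enumerate}
\end{corollary}

The last sentence of part 1 is Belkale's answer \cite{B} to a question of Katz. The bound in part 2 does not depend on the rank.

Closed criteria for unitarity and finiteness were known for particular spectral types. Schwarz treated the Gauss equation, Beukers and Heckman \cite{BH} the hypergeometric family, and Haraoka \cite{H} the Pochhammer family. Radchenko and Rodriguez Villegas \cite{RV} studied the Goursat case in rank four. For hypergeometric systems defined over $\Q$, Soundararajan's characterization of integral factorial ratios by the value of a norm \cite{So} is a criterion of the same kind as Theorem~\ref{thm:finite}.

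The starting point of this paper is the work of Gleizer \cite{G}. He solved the additive problem explicitly for the types in Simpson's list \cite{S2} and found when the invariant form is definite. This gave some faces of the Klyachko cone \cite{Kl}. He pointed to algebraic solutions as a further application. Theorems \ref{thm:finite} and \ref{thm:additive} answer these two questions for all rigid types.

For general rigid types there were procedures rather than formulas. Dettweiler and Sabbah \cite{DS} follow the Hodge data through each step of Katz's algorithm, and Negami \cite{N} computes the signature produced by a convolution step. Belkale \cite{B} characterizes unitary rigid systems through quantum Schubert calculus. Hodge numbers and parabolic degrees of hypergeometric systems were found by Fedorov \cite{Fe} and Fougeron \cite{Fo}. The roots in \eqref{eq:S} also govern Oshima's irreducibility conditions and connection formulas \cite{O}.

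Our proof rests on the local theorem of \cite{DS}. The new step is to find a quantity that changes by a single term under every simple reflection, and then to average it over the Galois group. We obtain a criterion for the finite cases; we do not enumerate them.

Section \ref{sec:families} makes the sum \eqref{eq:S} explicit for the classical families. Section \ref{sec:proofs} proves the results on local systems, and Section \ref{sec:cone} proves Theorem~\ref{thm:additive}. Two elementary lemmas are proved in the Appendix.

\section{The Main Results for the Classical Families}\label{sec:families}

Put $T=\sum_p\sum_{l<l'}\min(m_{p,l},m_{p,l'})$. By \eqref{eq:one}, the weights of all splittings add up to $n-1+T$. A real root $\beta$ with $0<\rk\beta<n$ and $(\alpha,\beta)>0$ always gives a splitting, because $\alpha-\beta$ is then a root. So a proposed list of splittings is complete as soon as its weights have the right sum.

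When $k=3$, we write $a_i,b_i,c_i$ for the exponents at the three points, in the order of the multiplicities shown.

\subsection{Hypergeometric Family}

The type $(n-1,1),(1^n),(1^n)$ has $n^2$ splittings, all of weight $1$, with $\lambda(\beta)=a_1+b_i+c_j$. An irreducible system of this type with rational exponents has finite monodromy exactly when
\[
\sum_{i,j}\rho(a_1+b_i+c_j)-\rho(a_1-a_2)
-\sum_{i<j}\bigl(\rho(b_i-b_j)+\rho(c_i-c_j)\bigr)=n-1.
\]

\begin{example}
Take the Gauss equation with exponent differences $\theta_1,\theta_2,\theta_3$. The four numbers $\lambda(\beta)$ are $x=\frac12(1-\theta_1-\theta_2-\theta_3)$ and $x+\theta_i$. If $x$ and all $\theta_i$ are positive, Theorem~\ref{thm:degree} gives
\[
2\delta=1-\theta_1-\theta_2-\theta_3.
\]
This is the area of the hyperbolic triangle with angles $\pi\theta_i$, divided by $\pi$.

For $\theta=(\frac12,\frac13,\frac15)$ the four numbers have denominator $60$. Then $S[\rho]=-\frac4{120}+\frac12+\frac13+\frac15=1$, and the group is finite. For $\theta=(\frac12,\frac13,\frac17)$ they have denominator $84$. Then $S[\rho]=\frac{20}{21}$, and the group is infinite.
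\end{example}

\subsection{Even, Odd and Exceptional Types}

The table lists $\lambda(\beta)$ for the other types studied in \cite{G}. They come from the classifications in \cite{S2,MWZ}. Every weight is $1$.

\begin{center}\small
\begin{tabular}{|l|l|c|}
\hline
type & $\lambda(\beta)$ & number\\
\hline
even family & $a_s+b_1+c_i$ & $4m$\\
$(m,m),(m,m-1,1),(1^{2m})$ & $a_1+a_2+b_1+b_2+c_i+c_j$, \ $i<j$ & $m(2m-1)$\\
\hline
odd family & $a_1+b_s+c_i$, \ $s\le2$ & $4m+2$\\
$(m+1,m),(m,m,1),(1^{2m+1})$ & $a_1+a_2+b_1+b_2+c_i+c_j$, \ $i<j$ & $m(2m+1)$\\
\hline
extra case & $a_1+b_i+c_j$ & $18$\\
$(4,2),(2,2,2),(1^6)$ & $u+c_i+c_j$, \ $2\le i<j$ & $10$\\
\hline
$E_8$ case & $a_s+b_i+c_1$ & $6$\\
$(3,3),(2,2,2),(2,1^4)$ & $a_1+a_2+b_i+b_j+c_1+c_l$, \ $i<j$, $l\ge2$ & $12$\\
 & $u+c_i+c_j$, \ $2\le i<j$ & $6$\\
\hline
\end{tabular}
\end{center}
Here $u=2a_1+a_2+b_1+b_2+b_3+c_1$. Each listed $\beta$ has rank one or is of hypergeometric type, and it satisfies $(\alpha,\beta)=1$. In each family the numbers in the last column add up to $n-1+T$.

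\begin{example}
In the even family with $m=2$, take
\[
a=(0,\tfrac12),\qquad b=(0,\tfrac13,\tfrac23),\qquad c=(\tfrac15,\tfrac25,\tfrac35,\tfrac45).
\]
The splittings contribute $-\frac15$ to $S[\rho]$, and the local terms contribute $\frac{16}5$. The total is $3=n-1$. This system is the four-dimensional representation of the alternating group $A_5$.

In the $E_8$ case, take
\[
a=(\tfrac14,\tfrac34),\qquad b=(0,\tfrac13,\tfrac23),\qquad c=(0,\tfrac15,\tfrac25,\tfrac35,\tfrac45).
\]
The three rows of the table contribute $-\frac1{12}$, $-\frac4{15}$ and $-\frac3{20}$. The local terms contribute $\frac{11}2$. The total is $5=n-1$. This is the six-dimensional irreducible representation of $SL_2(\mathbb F_5)$.
\end{example}

\subsection{Pochhammer Family}

Let $n\ge3$ and $k=n+1$, and let each $T_p$ have multiplicities $(n-1,1)$. Put $x=\sum_p\lambda_{p,1}$. There is one splitting of weight $n-1$, with $\lambda(\beta)=x$. There are also $n+1$ splittings of weight $1$, with $\lambda(\beta)=x-\lambda_{p,1}+\lambda_{p,2}$.

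\section{Proofs and Further Results}\label{sec:proofs}

\subsection{Hodge Data}

Suppose that $V$ carries a polarized complex variation of Hodge structure. Extend the flat bundle to $\CP^1$ so that its residues have the eigenvalues $\{\lambda_{p,l}\}\in[0,1)$. The Hodge filtration extends as well; let $E^j$ be its graded pieces. They are parabolic bundles. Let $m^j_{p,l}$ be the multiplicity of the weight $\{\lambda_{p,l}\}$ in $E^j$ at $z_p$. Then
\[
d_j=\deg E^j+\sum_{p,l}\{\lambda_{p,l}\}\,m^j_{p,l}.
\]
We collect these numbers in Laurent polynomials:
\[
R(t)=\sum_j(\rk E^j)\,t^j,\qquad M_{p,l}(t)=\sum_jm^j_{p,l}t^j,\qquad D(t)=\sum_jd_jt^j.
\]
Thus $D(1)=0$, and $\delta$ is the derivative of $D$ at $1$. None of these polynomials changes when $V$ is tensored with a unitary system of rank one.

We use the following published results.

\medskip\noindent
\textbf{(A)} \cite{S1,D}. An irreducible rigid local system with local eigenvalues of modulus one carries a polarized complex variation of Hodge structure. It is unique up to a shift of the index $j$. The invariant hermitian form has sign $(-1)^j$ on $E^j$.

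\medskip\noindent
\textbf{(B)} \cite{S1}. Taking the graded bundle, with its Higgs field $E^j\to E^{j-1}\otimes\Omega^1(\log)$, gives a bijection between the following two classes:
\begin{itemize}
\item irreducible polarizable variations with diagonalizable local monodromy;
\item stable graded parabolic Higgs bundles of parabolic degree zero whose residues vanish on the graded pieces of the parabolic filtrations.
\end{itemize}
The parabolic weights are the fractional parts of the exponents.

\medskip\noindent
\textbf{(C)} \cite{Z}, \cite[\S2]{DS}. Let $\iota$ be the inclusion of the punctured sphere into $\CP^1$, and let the local monodromies be diagonalizable. The $j$-th Hodge graded piece of $H^*(\CP^1,\iota_*V)$ is the hypercohomology of
\[
E^j\longrightarrow E^{j-1}_{>0}\otimes\Omega^1(\log).
\]
Here $E_{>0}^{j-1}$ is the kernel of the map from $E^{j-1}$ onto its graded pieces of weight zero at the punctures.

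\medskip\noindent
\textbf{(D)} \cite{K}, \cite[Theorem 3.1.2]{DS}. Let $V$ be irreducible of rank at least $2$. Put
\[
x=\{\lambda(e_0)\},\qquad y_{p,l}=\{\lambda_{p,l}-\lambda_{p,1}\}\quad(l\ge2).
\]
Assume that $x\ne0$, $y_{p,l}\ne0$ and $x+y_{p,l}\ne1$. For a further point $\zeta$, let $L_\zeta$ be the rank one system with exponent $-\lambda_{p,1}$ at $z_p$ and exponent $x$ at $\zeta$.

The middle convolution $V'$ of $V$, normalized by rank one twists, is an irreducible polarized variation on $\CP^1\setminus\{z_1,\dots,z_k\}$. Its fibre at $\zeta$ is $H^1(\CP^1,\iota_*(V\otimes L_\zeta))$. Its local monodromies are diagonalizable, its type is $s_{e_0}\alpha$, and its exponents may be chosen so that $\lambda'=\lambda\circ s_{e_0}$ on $\Lambda$. In particular,
\[
x'=1-x,\qquad y'_{p,l}=\{x+y_{p,l}\}.
\]
The same operation applied to $V'$ returns the local system $V$, up to a rank one twist. For $l\ge2$,
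\begin{equation}\label{eq:local}
M'_{p,l}=t^{\epsilon_{p,l}}M_{p,l},\qquad
\epsilon_{p,l}=\begin{cases}1,&x+y_{p,l}<1,\\0,&x+y_{p,l}>1.\end{cases}
\end{equation}
In this section a prime always refers to $V'$.

\begin{lemma}\label{lem:basic}
Let $V$ be irreducible and rigid, and put $\mu_{p,l}=\sum_j j\,m^j_{p,l}$.
\begin{enumerate}
\item We have $\delta(V)\ge0$, with equality if and only if $V$ is unitary.
\item For every real $\tilde\lambda$ close to $\lambda$ with $\tilde\lambda(\alpha)=\lambda(\alpha)$, there is an irreducible $\tilde V$ of type $\alpha$ with exponents $\tilde\lambda$. It satisfies
\[
\delta(\tilde V)=\delta(V)+\sum_{p,l}\mu_{p,l}\,(\tilde\lambda_{p,l}-\lambda_{p,l}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\sum d_j=0$, we have $\delta=-\sum_j\sum_{i<j}d_i$. The inner sum is the parabolic degree of the Higgs subbundle $\bigoplus_{i<j}E^i$. By (B) it is negative unless this subbundle is zero or everything. So $\delta\ge0$, with equality exactly when only one $E^j$ is nonzero. The invariant hermitian form is unique up to a real factor, so (A) gives part 1.

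For part 2, twist $V$ so that no exponent is an integer. Keep the graded Higgs bundle and its flags, and change only the weights. The total parabolic degree stays zero. The parabolic degrees of nonzero proper Higgs subbundles are negative and lie in finitely many cosets of $\Z$. Hence they are bounded away from zero. They change by $O(|\tilde\lambda-\lambda|)$, uniformly in the subbundle. So the Higgs bundle stays stable, and (B) gives $\tilde V$. The formula follows from the definition of $d_j$.
\end{proof}

\subsection{The Effect of One Convolution}

\begin{lemma}\label{lem:step}
In the situation of {\rm(D)},
\[
2\delta(V)+\sum_{p,\ l\ge2}m_{p,l}B(y_{p,l})
=2\delta(V')+\sum_{p,\ l\ge2}m_{p,l}B(y'_{p,l})+(n-n')B(x).
\]
\end{lemma}

\begin{proof}
Put $P_y(t)=y+(1-y)t$. First consider any variation as in (C) with $H^0=H^2=0$. Riemann--Roch gives
\begin{align*}
\chi(E^j)&=\deg E^j+\rk E^j,\\
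\chi\bigl(E^j_{>0}\otimes\Omega^1(\log)\bigr)&=\deg E^j-\rk E^j+\sum_{\{\lambda_{p,l}\}\ne0}m^j_{p,l}.
\end{align*}
So the generating polynomial of the Hodge numbers of $H^1$ is
\[
(t-1)D-(1+t)R+\sum_{\{\lambda_{p,l}\}\ne0}P_{\{\lambda_{p,l}\}}M_{p,l}.
\]

Apply this to $V\otimes L_\zeta$. Its monodromy at $\zeta$ is a nontrivial scalar, so $H^0=H^2=0$. The point $\zeta$ contributes $P_xR$ to the sum. Since $1+t-P_x=P_{1-x}$, we obtain
\begin{equation}\label{eq:forward}
R'+P_{1-x}R=(t-1)D+\sum_{p,\ l\ge2}P_{y_{p,l}}M_{p,l}.
\end{equation}

Now convolve $V'$. By (A) and (D), the result is $V$ with a shifted Hodge grading. The inequality $x'+y'_{p,l}<1$ holds exactly when $x+y_{p,l}>1$. So by \eqref{eq:local} the two convolutions together multiply each $M_{p,l}$ with $l\ge2$ by $t$. At least one of these polynomials is nonzero, so the shift is by $1$. Formula \eqref{eq:forward} for $V'$ therefore reads
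\begin{equation}\label{eq:backward}
tR+P_xR'=(t-1)D'+\sum_{p,\ l\ge2}P_{y'_{p,l}}t^{\epsilon_{p,l}}M_{p,l}.
\end{equation}

Put $t=e^s$ and expand at $s=0$. For $0<y<1$,
\[
P_y=t^{1-y}\Bigl(1+\tfrac12B(y)s^2+O(s^3)\Bigr),
\qquad
(t-1)D=\delta(V)\,s^2+O(s^3).
\]
Multiply \eqref{eq:forward} by $t^{1-x}$ and subtract \eqref{eq:backward}. On the left, the terms $t^{1-x}R'$ and $tR$ cancel. What remains is
\[
\tfrac12(n-n')B(x)\,s^2+O(s^3).
\]
On the right, we use the equality
\[
(1-x)+(1-y_{p,l})=(1-y'_{p,l})+\epsilon_{p,l},
\]
which holds in both cases of \eqref{eq:local}. What remains is
\[
\Bigl(\delta(V)-\delta(V')+\tfrac12\sum_{p,\ l\ge2}m_{p,l}\bigl(B(y_{p,l})-B(y'_{p,l})\bigr)\Bigr)s^2+O(s^3).
\]
Comparing the coefficients of $s^2$ proves the lemma.
\end{proof}

\subsection{The Degree Formula}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
For the induction we allow rank one, any order of the labels, and labels of multiplicity zero. Define
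\[
I(V)=2\delta(V)+\sum_p\sum_{l<l'}m_{p,l'}\,B(\lambda_{p,l}-\lambda_{p,l'}).
\]
Call $\lambda$ \emph{generic} if $\lambda(\beta)\notin\Z$ for every root $\beta\ne\pm\alpha$. This property is preserved when a reflection is applied to both $\alpha$ and $\lambda$. We claim that for generic $\lambda$
\begin{equation}\label{eq:claim}
I(V)=\Sigma_\alpha(B\circ\lambda),
\end{equation}
where $\Sigma_\alpha$ is the sum over roots defined in the Appendix.

We use induction on the height of $\alpha$. For $\alpha=e_0$ both sides vanish. By Lemma~\ref{lem:roots}(1), it is enough to find a simple root $e$ with $(\alpha,e)>0$ and to realize $s_e$ by an operation that lowers $I$ by $(\alpha,e)B(\lambda(e))$.

Suppose first that $m_{p,l}<m_{p,l+1}$ for some $p$ and $l$. Take $e=e_{p,l}$ and exchange the two labels. Only the term of this pair changes in $I$. It drops by
\[
(m_{p,l+1}-m_{p,l})\,B(\lambda_{p,l+1}-\lambda_{p,l})=(\alpha,e)B(\lambda(e)).
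\]

Otherwise the multiplicities at every point are nonincreasing. If $\alpha\ne e_0$, then $n\ge2$. Since $(\alpha,\alpha)>0$ and all $(\alpha,e_{p,l})\le0$, we have $(\alpha,e_0)>0$. Modulo $\Z$, the numbers $x$, $y_{p,l}$ and $x+y_{p,l}$ are values of $\lambda$ on roots of rank at most one. So they are not integers, and (D) applies. We have $n-n'=(\alpha,e_0)$. The terms of $I$ with $2\le l<l'$ are the same for $V$ and $V'$. Lemma~\ref{lem:step} now gives
\[
I(V)=I(V')+(\alpha,e_0)B(\lambda(e_0)).
\]
This proves \eqref{eq:claim}.

Order the multiplicities of the given $V$ to be nonincreasing. Then $m_{p,l'}=\min(m_{p,l},m_{p,l'})$ for $l<l'$. By Lemma~\ref{lem:roots}(3), equation \eqref{eq:claim} becomes $2\delta=S[B]$.

Finally, generic exponents are dense in the hyperplane on which $\lambda(\alpha)$ has a fixed value. The function $B$ is continuous. So Lemma~\ref{lem:basic}(2) extends the formula to every irreducible rigid $V$. The statement about definiteness is Lemma~\ref{lem:basic}(1).
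\end{proof}

\begin{corollary}\label{cor:mean}
If $V$ is irreducible and rigid, then $\lambda(\beta)\notin\Z$ for every splitting. Moreover, there is a constant $\kappa$ such that for all $p$ and $l$
\begin{align*}
\sum_j j\,m^j_{p,l}=\kappa\,m_{p,l}
&+\sum_{\text{\rm splittings}}w_\beta\,\beta_{p,l}\Bigl(\tfrac12-\{\lambda(\beta)\}\Bigr)\\
&-\sum_{l'\ne l}\min(m_{p,l},m_{p,l'})\Bigl(\tfrac12-\{\lambda_{p,l}-\lambda_{p,l'}\}\Bigr).
\end{align*}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:basic}(2), the sum $S[B]$ is an affine function of $\tilde\lambda$ near $\lambda$ on the hyperplane $\tilde\lambda(\alpha)=\lambda(\alpha)$. Near zero, $B(x)=|x|-x^2$. So $S[B]$ differs from a smooth function by the sum of the terms $w_\beta|\tilde\lambda(\beta)-\lambda(\beta)|$ with $\lambda(\beta)\in\Z$. No $\beta$ is proportional to $\alpha$, and all weights are positive. Hence there are no such terms. The formula follows by differentiating $2\delta=S[B]$ along the hyperplane.
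\end{proof}

The first assertion is known; see \cite{CB2,O}. If some $T_p$ has simple spectrum, as in all of Simpson's families, the second gives the Hodge degree of each of its eigenlines up to a common shift. It therefore gives the signature of the invariant form.

\subsection{Finite Monodromy}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $N$ be the level. By rigidity, the conjugate of $V$ by an automorphism of $\mathbb C$ depends only on the action of that automorphism on the $N$-th roots of unity. So the conjugates are systems $V_u$, indexed by $u\in(\Z/N)^\times$. The system $V_u$ is irreducible and rigid, of type $\alpha$, with exponents $u\lambda$.

In particular, all traces of the monodromy group lie in the $N$-th cyclotomic field. They are algebraic integers, by the integrality theorem for rigid local systems \cite{K,EG}.

If the group is finite, all $V_u$ are unitary. Conversely, suppose that all $V_u$ are unitary. Then all conjugates of all traces have modulus at most $n$, so there are only finitely many traces. An irreducible linear group with finitely many traces is finite, by Burnside's theorem. Thus the group is finite if and only if $\delta(V_u)=0$ for all $u$.

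These numbers are nonnegative, so they all vanish exactly when their mean does. Theorem~\ref{thm:degree}, Lemma~\ref{lem:average} and \eqref{eq:one} give
\begin{equation}\label{eq:mean}
\frac{12}{\varphi(N)}\sum_u\delta(V_u)=S[1-\rho]=n-1-S[\rho],
\end{equation}
where $\varphi$ is Euler's function. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:level}]
By Corollary~\ref{cor:mean}, every argument in \eqref{eq:S} has a denominator $q>1$ dividing $N$. If $N$ is prime, then $S[\rho]=-S[1]/N$, and \eqref{eq:mean} gives part 1.

For part 2 we may assume that $r=\max r_p$, so that $2\le r\le n$. Let $\ell$ be the least prime factor of $N$. We may assume that $\ell\ge3$. We have $|\rho|\le1/q$, and $\rho$ is positive only if $q$ has at least two prime factors. So all values of $\rho$ in \eqref{eq:S} lie between $-1/\ell$ and $1/(\ell(\ell+2))$. With $T$ as in Section~\ref{sec:families}, Theorem~\ref{thm:finite} gives
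\[
n-1\le\frac{n-1+T}{\ell(\ell+2)}+\frac T\ell .
\]
Equivalently, $(n-1)(\ell^2+2\ell-1)\le(\ell+3)T$. Hence $(n-1)(\ell-1)<T$.

Order the multiplicities to be nonincreasing. The inequality $(\alpha,e_0)\ge1$ says that $\sum_p(n-m_{p,1})\le2n-1$. By Chebyshev's sum inequality,
\[
T=\sum_{p,\ l\ge2}(l-1)m_{p,l}\le\frac r2\sum_p(n-m_{p,1})\le r(n-1)+\frac r2\le(r+1)(n-1).
\]
Therefore $\ell-1<r+1$.
\end{proof}

\begin{remark}
The bound $r+1$ cannot be replaced by $r-1$. For a prime $\ell$, take the hypergeometric system of rank $\ell$ with $a=(0,1/\ell)$, $b_i=i/\ell$ and $c_j=j/\ell-1/\ell^2$. It is irreducible by \cite{BH}. It has $S[\rho]=\ell-1$, level $\ell^2$, and $r=\ell$.
\end{remark}

\section{Connections with the Klyachko Cone}\label{sec:cone}

We use Crawley-Boevey's theorem \cite{CB1} for a real root $\alpha$. An irreducible tuple of type $\alpha$ with eigenvalues $\lambda$ and sum zero exists if and only if $\lambda(\alpha)=0$ and $\alpha$ is not a sum of two or more positive roots annihilated by $\lambda$. In that case all tuples in the same conjugacy classes with sum zero are conjugate.

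\begin{proof}[Proof of Theorem \ref{thm:additive}]
Write $\Phi(\lambda)=S[\,|x|\,]$. Suppose first that $\lambda$ vanishes on no element of $\Lambda$ other than the multiples of $\alpha$. Then an irreducible tuple $(A_p)$ exists. For $g=(g_1,\dots,g_k)$ near the identity and small $\varepsilon$, put
\[
\Psi_\varepsilon(g)=\frac{-1}{2\pi i\varepsilon}\,\log\prod_p\exp\bigl(-2\pi i\varepsilon\,g_pA_pg_p^{-1}\bigr).
\]
This map takes values in traceless matrices. It extends analytically to $\varepsilon=0$, where $\Psi_0(g)=\sum_pg_pA_pg_p^{-1}$. Only scalars commute with all the $A_p$, so $\Psi_0$ is a submersion at the identity. The implicit function theorem gives an irreducible local system $V_\varepsilon$ of type $\alpha$ with exponents $\varepsilon\lambda$, for all small $\varepsilon>0$.

By Theorem~\ref{thm:degree},
\[
2\delta(V_\varepsilon)=\varepsilon\,\Phi(\lambda)-\varepsilon^2S[x^2].
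\]
The left side is locally affine in $\varepsilon$ by Lemma~\ref{lem:basic}(2), so $S[x^2]=0$. Thus $\Phi(\lambda)\ge0$, with equality exactly when the $V_\varepsilon$ are unitary. By continuity, \eqref{eq:hlawka} holds on the whole hyperplane $\lambda(\alpha)=0$.

Still for generic $\lambda$, suppose that the $A_p$ are hermitian. Apply the implicit function theorem with unitary $g_p$ and with values in traceless hermitian matrices. This shows that the $V_\varepsilon$ are unitary. Conversely, suppose that they are unitary. Write their local monodromies as $\exp(-2\pi i\varepsilon H_p(\varepsilon))$, with $H_p(\varepsilon)$ hermitian and conjugate to $A_p$. Any limit point as $\varepsilon\to0$ is a hermitian tuple with sum zero, and it is conjugate to $(A_p)$. This proves the criterion for generic $\lambda$.

Now let $(A_p)$ be any irreducible tuple as in the theorem. By \cite{CB1}, we have $\lambda(\beta)\ne0$ for every splitting. So $\Phi$ is linear near $\lambda$. It is also nonnegative, so it vanishes at $\lambda$ if and only if it vanishes near $\lambda$.

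Since $\Psi_0$ is a submersion, the tuple deforms continuously as $\lambda$ moves in the hyperplane. Each nearby tuple is irreducible, and by rigidity it is conjugate to its adjoint. So it is self-adjoint for a nondegenerate hermitian form, unique up to a real factor. This form may be chosen continuously, so its definiteness is locally constant. Both conditions in the theorem are thus locally constant in $\lambda$, and the generic case applies.
\end{proof}

Fix an order of the eigenvalues of each $A_p$. The spectra of hermitian tuples with sum zero and with the coincidences prescribed by $\alpha$ form a face of the Klyachko cone. Theorem~\ref{thm:additive} says that a generic $\lambda$ with this order lies in the face exactly when $\Phi(\lambda)=0$. The same function $\Phi$ serves for all orders. For Simpson's types, one equation thus covers all the systems of inequalities that \cite{G} lists case by case.

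\begin{example}
For three $2\times2$ matrices with eigenvalues $\pm x,\pm y,\pm z$, inequality \eqref{eq:hlawka} is a form of Hlawka's inequality:
\[
|x+y+z|+|{-x}+y+z|+|x-y+z|+|x+y-z|\ \ge\ 2|x|+2|y|+2|z|.
\]
Equality holds exactly when $|x|,|y|,|z|$ satisfy the triangle inequalities.
\end{example}

\section{Appendix}

Let $\alpha$ be a positive real root, with labels in any order. For a real root $\beta$, put
\[
\beta^*=-s_\alpha\beta=(\alpha,\beta)\alpha-\beta .
\]
Let $\Delta(\alpha)$ be the set of real roots $\beta\ne\alpha$ such that $\beta$ and $\beta^*$ are both positive. On this set, $*$ is an involution without fixed points, and $(\alpha,\beta^*)=(\alpha,\beta)>0$. For a function $F$ on $\Lambda$ with $F(-\beta)=F(\beta)=F(\beta+\alpha)$, define
\[
\Sigma_\alpha F=\frac12\sum_{\beta\in\Delta(\alpha)}(\alpha,\beta)F(\beta).
\]
The next lemma is elementary root combinatorics; compare \cite{O}.

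\begin{lemma}\label{lem:roots}
The set $\Delta(\alpha)$ is finite, and it is empty if $\alpha$ is simple. Moreover:
\begin{enumerate}
\item If $e\ne\alpha$ is a simple root with $(\alpha,e)>0$, then
\[
\Sigma_\alpha F=(\alpha,e)F(e)+\Sigma_{s_e\alpha}(F\circ s_e).
\]
\item We have $\Sigma_\alpha1=\hgt\alpha-1$.
\item If $\alpha$ has positive rank and its multiplicities are nonincreasing at every point, then $\Sigma_\alpha F=\sum_{\text{\rm splittings}}w_\beta F(\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\alpha$ is simple, the relation $\beta+\beta^*=(\alpha,\beta)\alpha$ between positive roots forces $\beta=\alpha$. So $\Delta(\alpha)$ is empty.

In part 1, the reflection $s_e$ intertwines the involutions $*$ of $\alpha$ and of $s_e\alpha$. It keeps every positive root other than $e$ positive. We have $e\notin\Delta(s_e\alpha)$, because $(s_e\alpha,e)<0$. We have $e\in\Delta(\alpha)$, because $e^*$ has a positive coefficient at some other simple root. Hence
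\[
\Delta(\alpha)=s_e\Delta(s_e\alpha)\sqcup\{e,e^*\}.
\]
This proves part 1. Every nonsimple positive real root admits such an $e$, and $s_e$ lowers its height by $(\alpha,e)$. Finiteness and part 2 follow by induction.

For part 3, let $\beta\in\Delta(\alpha)$ and $w=(\alpha,\beta)$. Positive roots of rank zero pair nonpositively with $\alpha$, so $\beta$ and $\beta^*$ have positive rank. If $w=1$, then $\alpha=\beta+\beta^*$ is a splitting into real roots.

Let $w\ge2$. By the root string property \cite[Proposition 5.1]{Kac}, the vector $\gamma=\alpha-\beta$ is a root. It is imaginary, since $(\gamma,\gamma)=4-2w\le0$. We have $s_\alpha\gamma=-(\alpha-\beta^*)$. Reflections preserve the sign of an imaginary root \cite[Proposition 5.2]{Kac}. So exactly one of $\alpha-\beta$ and $\alpha-\beta^*$ is positive. It has positive rank, because all roots of rank zero are real. Thus each pair $\{\beta,\beta^*\}$ gives exactly one splitting, of weight $w$.

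Conversely, let $\alpha=\beta+\gamma$ be a splitting with $\beta$ real. Then $w=(\alpha,\beta)=2-\frac12(\gamma,\gamma)\ge1$, and $\beta^*=(w-1)\alpha+\gamma$ is positive. So $\beta\in\Delta(\alpha)$.
\end{proof}

For nonincreasing multiplicities,
\[
\hgt\alpha=n+\sum_{p,l}(l-1)m_{p,l}=n+T.
\]
So parts 2 and 3 give \eqref{eq:one}. Part 1 also shows how to list the splittings of any given type: one runs Katz's algorithm once, on the multiplicities alone.

\begin{lemma}\label{lem:average}
For $x\in\frac1N\Z$,
\[
\frac1{\varphi(N)}\sum_{u\in(\Z/N)^\times}B(ux)=\frac{1-\rho(x)}6.
\]
\end{lemma}

\begin{proof}
Let $q$ be the denominator of $x$. The classes $ux$ are equidistributed over the $\varphi(q)$ elements of order $q$ in $\Q/\Z$. For every $d\ge1$,
\[
\sum_{j=0}^{d-1}B(j/d)=\frac16\Bigl(d-\frac1d\Bigr).
\]
By M\"obius inversion, the sum of $B$ over the elements of order $q$ is
\[
\frac16\Bigl(\varphi(q)-\frac1q\prod_{\ell\mid q}(1-\ell)\Bigr).
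\]
Dividing by $\varphi(q)=q\prod_{\ell\mid q}(1-1/\ell)$ gives the formula.
\end{proof}

\begin{thebibliography}{MWZ}

\bibitem[B]{B} P.~Belkale, \emph{Rigid local systems and the multiplicative eigenvalue problem}, Ann. of Math. 195 (2022), 911--995.

\bibitem[BH]{BH} F.~Beukers, G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem[CB1]{CB1} W.~Crawley-Boevey, \emph{On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero}, Duke Math. J. 118 (2003), 339--352.

\bibitem[CB2]{CB2} W.~Crawley-Boevey, \emph{Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity}, Publ. Math. IH\'ES 100 (2004), 171--207.

\bibitem[D]{D} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete Groups in Geometry and Analysis, Birkh\"auser, 1987, 1--19.

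\bibitem[DS]{DS} M.~Dettweiler, C.~Sabbah, \emph{Hodge theory of the middle convolution}, Publ. RIMS 49 (2013), 761--800.

\bibitem[EG]{EG} H.~Esnault, M.~Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018), 4279--4292.

\bibitem[Fe]{Fe} R.~Fedorov, \emph{Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles}, IMRN (2018), 5583--5608.

\bibitem[Fo]{Fo} C.~Fougeron, \emph{Parabolic degrees and Lyapunov exponents for hypergeometric local systems}, arXiv:1701.08387.

\bibitem[G]{G} O.~Gleizer, \emph{Some explicit solutions of the additive Deligne--Simpson problem and their applications}, Adv. Math. 178 (2003), 311--374.

\bibitem[H]{H} Y.~Haraoka, \emph{Finite monodromy of Pochhammer equation}, Ann. Inst. Fourier 44 (1994), 767--810.

\bibitem[Kac]{Kac} V.~Kac, \emph{Infinite Dimensional Lie Algebras}, third edition, Cambridge University Press, 1990.

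\bibitem[K]{K} N.~Katz, \emph{Rigid Local Systems}, Ann. of Math. Studies 139, Princeton University Press, 1996.

\bibitem[Kl]{Kl} A.~Klyachko, \emph{Stable bundles, representation theory and Hermitian operators}, Selecta Math. 4 (1998), 419--445.

\bibitem[MWZ]{MWZ} P.~Magyar, J.~Weyman, A.~Zelevinsky, \emph{Multiple flag varieties of finite type}, Adv. Math. 141 (1999), 97--118.

\bibitem[N]{N} H.~Negami, \emph{A closed signature formula for the Katz--Long--Moody Hermitian form}, arXiv:2609.11793.

\bibitem[O]{O} T.~Oshima, \emph{Fractional Calculus of Weyl Algebra and Fuchsian Differential Equations}, MSJ Memoirs 28, 2012.

\bibitem[RV]{RV} D.~Radchenko, F.~Rodriguez Villegas, \emph{Goursat rigid local systems of rank four}, preprint, 2018.

\bibitem[S1]{S1} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem[S2]{S2} C.~Simpson, \emph{Products of matrices}, Canadian Math. Soc. Conf. Proc. 12 (1992), 157--185.

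\bibitem[So]{So} K.~Soundararajan, \emph{Integral factorial ratios}, Duke Math. J. 171 (2022), 633--672.

\bibitem[Z]{Z} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979), 415--476.

\end{thebibliography}
\end{document}
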